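\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\LV}{\mathrm{LV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Kk}{\mathcal{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Beyond the fourth moment]{Beyond the fourth moment: new large value theorems, zero density estimates in degree two, and products of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the large value bound given by the fourth moment of a Dirichlet polynomial is never sharp once the length exceeds $T^{1/2+\eps}$: a power can be saved for every $1/2\le\sigma<1$, also in the presence of Dirichlet characters. As consequences, we improve the classical zero density estimate for $L$-functions of holomorphic cusp forms on all of $1/2<\sigma\le 3/4$, and we count products of two primes of the same size in almost all intervals of length $x^\eps$. Combined with the recent zero-free half-plane, the method shows that almost every reduced class modulo $q$ is a product of two primes at most $q^{1/2+\eps}$.
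\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove a new bound for the large value exponent $\LV(\sigma,\tau)$ of Tao, Trudgian and Yang \cite{tty}. Informally, $N^{\LV(\sigma,\tau)}$ is the largest number of well separated points, in an interval of length $N^\tau$, at which a Dirichlet polynomial of length $N$ with bounded coefficients can have size $N^\sigma$. Montgomery's conjecture predicts $\LV(\sigma,\tau)\le 2-2\sigma$ for $\sigma>1/2$. Orthogonality, applied to the polynomial and to its square, gives
\begin{equation}\label{classical}
\LV(\sigma,\tau)\le\min(\tau+1-2\sigma,\ 4-4\sigma)\qquad(1\le\tau\le2).
\end{equation}

The Hal\'asz--Montgomery method \cite{montgomery} and its developments \cite{huxley,jutila,hb,bourgain} improve on \eqref{classical} only for $\sigma>3/4$. Guth and Maynard \cite{gm} reached $\sigma>7/10$, and their method has been extended to characters \cite{cgl} and to unbounded coefficients \cite{cossaboom}. For $\sigma\le7/10$ we know of no improvement of \eqref{classical} in the literature. The obstacles are discussed in Guth's survey \cite{guth}.

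We show that the second bound in \eqref{classical} can be lowered for every $\sigma<1$ and every $\tau<2$. The table lists some consequences. In its last two rows, the earlier exponents are those given by the zero density estimates of \cite{gm,cgl}, together with \cite{openai} in the last row.

\begin{center}
\begin{tabular}{lll}
Problem & Earlier & This paper\\
\hline
$\LV(\sigma,\tau)$ for $\sigma\le 3/4$ and $\tau$ just below $2$ & $4-4\sigma$ & power saving\\
Zeroes of cusp form $L$-functions, $\sigma\le 7/10$ & $T^{4(1-\sigma)/(3-2\sigma)}$ & power saving\\
$pp'$ with $p\asymp p'$, in almost all $[x,x+x^\theta]$ & $\theta>2/15$ & $\theta>0$\\
$pp'$ with $p,p'\le q^\theta$, in almost all classes mod $q$ & $\theta>7/12$ & $\theta>1/2$\\
\hline
\end{tabular}
\end{center}

The main new ingredient is an approximate identity (Proposition \ref{identity}). We count weighted solutions of
\[
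knm-\ell\ell'=h
\]
with $n,m,\ell\asymp N$ and with $k,h$ small, first as a congruence modulo $\ell$ and then as a congruence modulo $\ell'$. In both cases $n$ and $m$ fill most of a residue system, so the short sum over $h$ is enough to separate them. It follows that a certain quadratic form is essentially unchanged when its argument is dilated by $k$. A set of large values that saturates the fourth moment then produces many nearly orthogonal vectors on which one form is large, and a Hilbert--Schmidt bound rules this out.

The individual devices are classical. The opening Cauchy--Schwarz step is that of Hal\'asz and Montgomery. Switching to the complementary divisor is familiar from the dispersion method, and the use of powers in the large sieve is due to Linnik \cite{linnik}. The auxiliary multiplier $k$ is in the spirit of \cite{hb} and of the amplification in \cite{dfi}.

\begin{remark}[The size of the saving]\label{delta}
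For $0<\eps\le1$, we write $\delta(\eps)$ for either of the functions
\[
\delta_1(\eps)\coloneqq\eps^2/2500,\qquad \delta_2(\eps)\coloneqq\eps/140.
\]
Every statement involving $\delta$ holds for both. With $\delta_1$ the proofs use only classical results. With $\delta_2$ they also use the theorem of the recent preprint \cite[Theorem 1.1]{openai}, that no Dirichlet $L$-function vanishes in $\mathrm{Re}(s)>7/8$. That theorem is otherwise needed only for Theorem \ref{progressions}. We have not optimised the constants.
\end{remark}

\subsection{New results}
We prove the following.
\begin{itemize}
\item The large value theorem
\[
\LV(\sigma,\tau)\le\max\bigl(2-2\sigma,\ 4-4\sigma-\delta(2-\tau)\bigr)\qquad(1/2\le\sigma\le1,\ 1\le\tau<2),
\]
and its analogue with Dirichlet characters (Theorem \ref{main}).
\item A power saving in the fourth moment of any Dirichlet polynomial of length $T^{1/2+\eps}$, away from values of nearly maximal size (Corollary \ref{fourth}).
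\item A zero density estimate for $L$-functions of degree two which beats the classical one for every $1/2<\sigma\le3/4$ (Theorem \ref{density}).
\item Results on products of two primes with the optimal exponents $0$ and $1/2$, which would otherwise call for the density hypothesis (Theorems \ref{intervals} and \ref{progressions}).
\end{itemize}

\subsection{Future directions}
Our results do not improve the zero density exponent of the Riemann zeta-function itself. The critical case of Ingham's bound is a sixth moment, which pairs a polynomial of length $N$ with one of length $N^2$. There the variables $n,m$ above occupy only a thin set of residues modulo $\ell$, and our argument breaks down. An analogue of Corollary \ref{fourth} for these lengths would improve Ingham's bound for all $\sigma>1/2$. It would also be of interest to increase the savings, which at present are numerically small.

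\section{Notation}

\subsection{Asymptotic notation}
We follow the conventions of \cite[\S2.1]{tty}. The parameter $N$ tends to infinity along a sequence, which we may refine. A quantity is \emph{fixed} if it does not depend on $N$, and implied constants may depend on fixed quantities. We write $X\lesssim Y$ for $X\ll N^{o(1)}Y$, and $n\sim N$ for $N\le n\le 2N$. The divisor bound is used without comment.

\subsection{Functions on a group}\label{group}
In Sections \ref{switch} and \ref{lv} we fix $0<\eps\le1$, and take a natural number $q$ and a real $T\ge1$ with
\[
Z\coloneqq qT=N^{2-\eps+o(1)}.
\]
We put $\Delta\coloneqq N^2/Z=N^{\eps+o(1)}$. In those sections \emph{the letters $k,\ell,\ell',m,n$ denote natural numbers coprime to $q$}. The reader interested only in $\LV(\sigma,\tau)$ may take $q=1$.

Let $G\coloneqq(\Z/q\Z)^\times\times(0,\infty)$, with the product of the uniform probability measure and $dy/y$. We identify $n/m$ with $(n\overline m,n/m)\in G$. Two elements $(c,y),(c',y')$ are \emph{close} if $c=c'$ and $|\log(y/y')|\le1/T$.

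The characters of $G$ are the pairs $\omega=(\chi,t)$, with $\omega(c,y)=\chi(c)y^{-it}$. We set $\hat f(\omega)\coloneqq\int_Gf\overline\omega$. Plancherel's theorem holds for the measure $d\omega$ given by summing over $\chi$ and integrating against $dt/2\pi$. A set $W$ of characters is \emph{separated} if its elements satisfy $|t|\le T$, and distinct elements with the same $\chi$ satisfy $|t-t'|\ge1$.

Fix a smooth even $\psi\ge0$ of integral $1$, supported in $[-\frac1{10},\frac1{10}]$, and let
\[
K(c,y)\coloneqq\varphi(q)\,1_{c=1}\,T\psi(T\log y).
\]
Then $\|K\|_1=1$ and $\|K\|_\infty\ll Z$. Both $K$ and $K*K$ are supported on elements close to the identity. We have $\hat K(\chi,t)\ll(1+|t|/T)^{-1}$, and $\frac12\le\hat K(\chi,t)\le1$ for $|t|\le T$.

A \emph{test function} is a bounded measurable $f$ on $G$ supported in $|\log y|\le2$. Its smoothing $F=f*K$ is supported in $|\log y|\le3$ and obeys
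\begin{equation}\label{lip}
|F|\le\|f\|_\infty,\qquad |F(c,y)-F(c,y')|\ll\|f\|_\infty T|\log(y/y')|.
\end{equation}

\section{Character sums and divisor switching}\label{switch}

Set $H\coloneqq\lfloor\Delta^{6/7}\rfloor$. Let $E(\ell)$ be the maximum of
\[
\Bigl|\sum_{h\le Y}\xi(h)-1_{\xi\text{ principal}}\,Y\frac{\varphi(\ell_0)}{\ell_0}\Bigr|
\]
over divisors $\ell_0$ of $\ell$, characters $\xi$ modulo $\ell_0$, and real $0\le Y\le H$.

\begin{lemma}[Short character sums on average]\label{char}
If $Q=N^{O(1)}$, then $\sum_{\ell\le Q}E(\ell)\lesssim QH^{5/6}$.
\end{lemma}

\begin{proof}
For $b>1$, let $E^*(b)$ be the maximum of $|\sum_{h\le Y}\xi(h)|$ over primitive $\xi$ modulo $b$ and $Y\le H$. By M\"obius inversion, $E(\ell)\lesssim1+\sum_{1<b\mid\ell}E^*(b)$. Hence
\[
\sum_{\ell\le Q}E(\ell)\lesssim Q+Q\sum_{1<b\le Q}\frac{E^*(b)}b.
\]
For $b\le2H$, the P\'olya--Vinogradov inequality gives $E^*(b)\lesssim H^{1/2}$. It remains to show that $\sum_{b\sim X}E^*(b)\lesssim XH^{5/6}$ when $2H\le X\le Q$.

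Let $j$ be the least integer with $H^j\ge X^2$. Then $j\ge3$, and $j$ is bounded. Detecting the condition $h\le Y$ with additive characters, we have
\[
\Bigl|\sum_{h\le Y}\xi(h)\Bigr|\le\int_0^1\Bigl|\sum_{h\le H}\xi(h)e(h\theta)\Bigr|\min(H,\|\theta\|^{-1})\,d\theta,
\]
where the weight has integral $O(\log H)$. We apply H\"older's inequality, and then the large sieve
\[
\sum_{b\le 2X}\ \sum_{\xi\bmod b\text{ primitive}}\Bigl|\sum_{h\le H^j}c_h\xi(h)\Bigr|^2\ll(X^2+H^j)\sum_h|c_h|^2
\]
(see \cite[Theorem 7.13]{ik}) to the $j^{\mathrm{th}}$ power of the inner sum. This gives $\sum_{b\sim X}E^*(b)^{2j}\lesssim H^{2j}$, and so $\sum_{b\sim X}E^*(b)\lesssim X^{1-1/2j}H$. Finally $X^2>H^{j-1}$, whence $X^{-1/2j}\le H^{-(j-1)/4j}\le H^{-1/6}$.
\end{proof}

\begin{lemma}[Separation of variables]\label{mixing}
Let $N\ll\ell\le N^{O(1)}$, and let $\alpha_n,\beta_m$ be $1$-bounded. Then for any $k$,
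\[
\frac1H\sum_{h\le H}\ \sum_{\substack{n,m\sim N\\ knm\equiv hq\ (\ell)}}\alpha_n\beta_m=\frac1\ell\sum_{n\sim N}\alpha_n\sum_{m\sim N}\beta_m+O\Bigl(kN^{1+o(1)}\frac{E(\ell)}H\Bigr).
\]
\end{lemma}

\begin{proof}
There are $N^{o(1)}$ choices of $e_1=(n,\ell)$ and $e_2=(m,\ell)$, so we may fix them. Write $n=e_1n'$ and $m=e_2m'$. The number $e\coloneqq(knm,\ell)$ equals $(ke_1e_2,\ell)$, and is thus fixed too. Put $\ell_0\coloneqq\ell/e$.

Since $(q,\ell)=1$, the congruence forces $h=eh'$ with $h'q\equiv knm/e\pmod{\ell_0}$, and $knm/e$ is coprime to $\ell_0$. The number of such $h\le H$ is therefore
\[
\frac1{\varphi(\ell_0)}\sum_{\xi\bmod\ell_0}\xi(q)\overline\xi\Bigl(\frac{knm}e\Bigr)\sum_{h'\le H/e}\xi(h')=\frac H\ell+\frac1{\varphi(\ell_0)}\sum_{\xi\bmod\ell_0}s_\xi\,\overline\xi(n')\overline\xi(m'),
\]
where the $s_\xi$ are independent of $n',m'$ and satisfy $|s_\xi|\le E(\ell)$. The first term gives the main term.

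For the second term, orthogonality gives, with $n'$ restricted as above,
\[
\frac1{\varphi(\ell_0)}\sum_\xi\Bigl|\sum_{n'}\alpha_{e_1n'}\overline\xi(n')\Bigr|^2\ll\frac N{e_1}\Bigl(1+\frac{Ne}{e_1\ell}\Bigr)\ll kN\frac{e_2}{e_1},
\]
because $N\ll\ell$ and $e\le ke_1e_2$. The corresponding bound for $m'$ is $kNe_1/e_2$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}[Dilation identity]\label{identity}
Let $f$ be a test function, $F=f*K$, and $k\le 2N$. For any $1$-bounded $\alpha_n$,
\[
\sum_\ell\frac1\ell\Bigl|\sum_{n\sim N}\alpha_nF\Bigl(\frac\ell n\Bigr)\Bigr|^2=\sum_{\ell'}\frac1{\ell'}\Bigl|\sum_{n\sim N}\overline{\alpha_n}F\Bigl(\frac{kn}{\ell'}\Bigr)\Bigr|^2+O\bigl(\|f\|_\infty^2k^2N^{2+o(1)}\Delta^{-1/7}\bigr).
\]
\end{proposition}

\begin{proof}
Normalise $\|f\|_\infty=1$. Let $\mathcal X$ be the set of tuples $(\ell,\ell',n,m,h)$ with $n,m\sim N$, $1\le h\le H$ and
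\begin{equation}\label{equation}
knm-\ell\ell'=hq.
\end{equation}
Since $Hq=o(N^2)$, the integer $knm-hq$ is positive. It is also coprime to $q$. By the divisor bound, $|\mathcal X|\lesssim N^2H$. We evaluate
\[
\Sigma\coloneqq\frac1H\sum_{\mathcal X}\alpha_nF(\ell/n)\cdot\overline{\alpha_mF(\ell/m)}
\]
in two ways.

First fix $\ell$, which is $\asymp N$ by the support of $F$. There is exactly one $\ell'$ satisfying \eqref{equation} if $knm\equiv hq\pmod\ell$, and none otherwise. By Lemmas \ref{mixing} and \ref{char}, $\Sigma$ equals the left-hand side of the proposition up to an error $\lesssim kN^2H^{-1/6}$.

Next, by \eqref{equation} the elements $\ell/n$ and $km/\ell'$ of $G$ have the same first coordinate. Their second coordinates have ratio $1+O(Hq/N^2)$. Thus \eqref{lip} gives
\[
F(\ell/n)=F(km/\ell')+O(H/\Delta),
\]
and the same holds with $n$ and $m$ exchanged. Consequently
\[
\Sigma=\frac1H\sum_{\mathcal X}\alpha_n\overline{F(kn/\ell')}\cdot\overline{\alpha_m}F(km/\ell')+O(N^{2+o(1)}H/\Delta).
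\]
Now fix $\ell'$, which is $\asymp kN$. The variable $\ell$ is replaced by the congruence $knm\equiv hq\pmod{\ell'}$. By Lemmas \ref{mixing} and \ref{char}, the last sum equals the main term on the right-hand side of the proposition, up to an error $\lesssim k^2N^2H^{-1/6}$. Both $H^{-1/6}$ and $H/\Delta$ are $O(\Delta^{-1/7})$.
\end{proof}

\section{Large value theorems}\label{lv}

We recall the exponent of \cite{tty}.

\begin{definition}[Large value exponent]
For fixed $1/2\le\sigma\le1$ and $\tau\ge0$, let $\LV(\sigma,\tau)$ be the least fixed $\rho$ with the following property. If $a_n$ is $1$-bounded and $|\sum_{n\sim N}a_nn^{-it}|\ge N^{\sigma+o(1)}$ on a $1$-separated subset $W$ of an interval of length $N^{\tau+o(1)}$, then $|W|\lesssim N^\rho$.
\end{definition}

We shall use the following known facts.
\begin{itemize}
\item[(i)] The mean value theorem \cite[Theorem 6.4]{montgomery}: for $T'\ge1$,
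\begin{equation}\label{mvt}
\sum_{\chi\bmod q}\int_{-T'}^{T'}\Bigl|\sum_{n\le X}c_n\chi(n)n^{-it}\Bigr|^2dt\ll(qT'+X)\sum_n|c_n|^2.
\end{equation}
\item[(ii)] The Hal\'asz--Montgomery inequality \cite[Chapter 8]{montgomery}: if $W$ is separated and $a_n$ is $1$-bounded, then
\begin{equation}\label{hm}
\sum_{\omega\in W}\Bigl|\sum_{n\sim N}a_n\omega(n)\Bigr|^2\ll(N+|W|Z^{1/2})N\log^2N.
\end{equation}
\item[(iii)] The relations \cite[\S5]{tty}
\begin{equation}\label{relations}
\LV(\sigma,\tau)\le\tau+1-2\sigma\quad(\tau\ge1),\qquad\LV(\sigma,j\tau)\le j\LV(\sigma,\tau)\quad(j=1,2,\dots).
\end{equation}
\end{itemize}

\subsection{Averaging over dilations}

We begin with two standard estimates on the spacing of fractions.

\begin{lemma}[Spacing]\label{spacing}\
\begin{itemize}
\item[(i)] For $\gamma\in G$ and $g\ge1$, there are $O(1+\Delta/g^2)$ pairs $n,m\sim N$ such that $(n,m)=g$ and $n/m$ is close to $\gamma$.
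\item[(ii)] For any test function $f$, we have
\[
\sum_{n,m\sim N}|(f*K)(n/m)|\lesssim N^2\bigl(\|f\|_1+\Delta^{-1/2}\|f\|_2\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the vectors $(n/g,m/g)$ have distinct slopes and lie in a lattice of determinant $q$. They also lie in a triangle of area $O(N^2/g^2T)$ with a vertex at the origin. If we order them by slope, consecutive vectors span non-overlapping triangles of area at least $q/2$ inside it. This gives (i).

For (ii), let $w_g(\gamma)\coloneqq\sum_{(n,m)=g}K(\gamma^{-1}n/m)$, with $n,m\sim N$. The sum in question is at most $\sum_{g\le2N}\int|f|w_g$. We have $\|w_g\|_1\ll N^2/g^2$, and (i) gives $\|w_g\|_\infty\ll Z(1+\Delta/g^2)$. Hence $\|w_g\|_\infty\ll N^2/g^2$ for $g\le\Delta^{1/2}$, while $\|w_g\|_2\ll N^2\Delta^{-1/2}/g$ for $g>\Delta^{1/2}$. Summing over $g$ gives (ii).
\end{proof}

Let $N^c\le r\le N$ for some fixed $c>0$, and let $\Kk$ be the set of integers in $(r,2r]$ coprime to $q$. Then $|\Kk|=rN^{o(1)}$. For a test function $f$ we write $f_k(\gamma)\coloneqq f(k\gamma)$, and we let
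\[
\mathbf H\coloneqq\bigl(\langle f_k,f_{k'}\rangle\bigr)_{k,k'\in\Kk}
\]
be the Gram matrix of these dilates. Its trace is $|\Kk|\,\|f\|_2^2$.

\begin{proposition}[Control by the Gram matrix]\label{control}
Let $f$ be a test function and $F=f*K$. For any $1$-bounded $\alpha_n$,
\[
\frac1{N^2}\sum_\ell\frac1\ell\Bigl|\sum_{n\sim N}\alpha_nF\Bigl(\frac\ell n\Bigr)\Bigr|^2\lesssim\|f\|_\infty^2r^2\Delta^{-1/7}+\frac{\|\mathbf H\|_\HS}r+\Delta^{-1/2}\|f\|_2^2.
\]
\end{proposition}

\begin{proof}
Let $v_\ell(\gamma)\coloneqq\sum_{n\sim N}\alpha_nK(\gamma^{-1}n/\ell)$, so that
\[
\sum_{n\sim N}\overline{\alpha_n}F(kn/\ell)=\langle f_k,v_\ell\rangle.
\]
For $k\in\Kk$ this vanishes unless $\ell$ lies in a certain range $\ell\asymp rN$, to which we now restrict. We average Proposition \ref{identity} over $k\in\Kk$. It then suffices to prove
\begin{equation}\label{target}
\sum_{k\in\Kk}\sum_{\ell\asymp rN}|\langle f_k,v_\ell\rangle|^2\lesssim rN^3\bigl(\|\mathbf H\|_\HS+\Delta^{-1/2}\operatorname{tr}\mathbf H\bigr).
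\end{equation}

The Gram matrix $\mathbf G$ of the $v_\ell$ has entries
\[
\mathbf G(\ell,\ell')=\sum_{n,m\sim N}\alpha_n\overline{\alpha_m}\,(K*K)\Bigl(\frac{n\ell'}{m\ell}\Bigr).
\]
Each term is $O(Z)$, and vanishes unless $n/m$ is close to $\ell/\ell'$. Write $\mathbf G=\mathbf G_1+\mathbf G_2$, where $\mathbf G_1$ collects the terms with $(n,m)\le\Delta^{1/2}$. Both matrices are Hermitian. By Lemma \ref{spacing}(i), the entries of $\mathbf G_1$ are $O(Z\Delta)=O(N^2)$. Hence
\[
\|\mathbf G_1\|_\HS\ll rN^3.
\]

We bound $\mathbf G_2$ by its row sums. Fix $\ell$ and $g=(n,m)>\Delta^{1/2}$, and write $n=gb$, $m=gb'$. A non-zero term has
\[
b\ell'\equiv b'\ell\pmod q,\qquad|b\ell'-b'\ell|\ll\frac{rN^2}{gT}.
\]
For each of the $O(N/g)$ choices of $b'$, the integer $b\ell'$ thus takes $O(1+r\Delta/g)$ values. Each value has $N^{o(1)}$ factorisations. By the Schur test,
\[
\|\mathbf G_2\|_\op\lesssim Z\sum_{\Delta^{1/2}<g\le2N}\frac Ng\Bigl(1+\frac{r\Delta}g\Bigr)\lesssim rN^3\Delta^{-1/2}.
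\]

The left-hand side of \eqref{target} is the trace of the product of the positive operators $\sum_\ell\langle\cdot,v_\ell\rangle v_\ell$ and $\sum_k\langle\cdot,f_k\rangle f_k$. These have the same non-zero eigenvalues as $\mathbf G$ and $\mathbf H$. By von Neumann's trace inequality, the trace is at most $\sum_i\lambda_i(\mathbf G)\lambda_i(\mathbf H)$, with eigenvalues in decreasing order. Weyl's inequality gives $\lambda_i(\mathbf G)\le\lambda_i(\mathbf G_1)+\|\mathbf G_2\|_\op$. The trace is therefore at most
\[
\|\mathbf G_1\|_\HS\|\mathbf H\|_\HS+\|\mathbf G_2\|_\op\operatorname{tr}\mathbf H,
\]
and \eqref{target} follows.
\end{proof}

The trivial bound is $\|\mathbf H\|_\HS\ll r\|f\|_2^2$. One can do better when $f$ has no large Fourier coefficient.

\begin{lemma}[Dilates are nearly orthogonal]\label{gram}
Let $f$ be a test function with $|\hat f(\chi,t)|\le U(1+|t|/T)^{-1}$ for all $(\chi,t)$.
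\begin{itemize}
\item[(i)] If $r=Z^{1/j}$ for a fixed integer $j\ge2$, then $\|\mathbf H\|_\HS\lesssim r\|f\|_2^{2-1/j}U^{1/j}$.
\item[(ii)] By the zero-free half-plane of \cite{openai}, $\|\mathbf H\|_\HS\lesssim rU\|f\|_2+r^{7/8}\|f\|_2^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $c_k$ with $\sum|c_k|^2=1$, and let $C(\omega)\coloneqq\sum_{k\in\Kk}c_k\omega(k)$. The polynomial $C^j$ has length $O(Z)$, and its coefficients have $\ell^2$ norm $\lesssim1$. Applying \eqref{mvt} on dyadic ranges of $t$, we get $\int|\hat f|^2|C|^{2j}\,d\omega\lesssim U^2Z$. By the Plancherel and H\"older inequalities,
\[
\Bigl\|\sum_kc_kf_k\Bigr\|_2^2=\int|\hat f|^2|C|^2\,d\omega\lesssim\|f\|_2^{2-2/j}U^{2/j}r.
\]
This bounds $\|\mathbf H\|_\op$. The claim follows from $\|\mathbf H\|_\HS^2\le\|\mathbf H\|_\op\operatorname{tr}\mathbf H$.

For (ii), Plancherel's theorem gives
\[
\|\mathbf H\|_\HS^2=\iint|\hat f(\omega)|^2|\hat f(\omega')|^2\Bigl|\sum_{k\in\Kk}\omega(k)\overline{\omega'(k)}\Bigr|^2d\omega\,d\omega'.
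\]
By Littlewood's argument \cite[\S14.2]{titchmarsh}, the zero-free half-plane implies $L(s,\chi)\ll(q(2+|s|))^{\eta}$ for $\mathrm{Re}(s)\ge7/8+\eta$, away from the pole, for any fixed $\eta>0$. Perron's formula then gives
\[
\sum_{k\in\Kk}\chi(k)k^{-iu}\lesssim1_{\chi\text{ principal}}\frac r{1+|u|}+r^{7/8}\qquad(|u|\le2N^{10}).
\]
So the region $|t|,|t'|\le N^{10}$ contributes $\lesssim r^2U^2\|f\|_2^2+r^{7/4}\|f\|_2^4$. The integral of $|\hat f|^2$ over $|t|>N^{10}$ is $O(U^2)$, so the remaining region contributes $O(r^2U^2\|f\|_2^2)$.
\end{proof}

\subsection{New large value theorems}

\begin{theorem}[Beyond the fourth moment]\label{main}
Fix $0<\eps\le1$ and $1/2\le\sigma\le1$, and suppose that $qT\le N^{2-\eps+o(1)}$. Let $a_n$ be $1$-bounded, and let $W$ be a separated set of pairs $\omega=(\chi,t)$ on which
\[
D(\omega)\coloneqq\sum_{n\sim N}a_n\chi(n)n^{-it}
\]
has magnitude at least $N^{\sigma+o(1)}$. Then
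\[
|W|\lesssim N^{2-2\sigma}+N^{4-4\sigma-\delta(\eps)}.
\]
In particular, for $1\le\tau<2$,
\begin{equation}\label{new-lv}
\LV(\sigma,\tau)\le\max\bigl(2-2\sigma,\ 4-4\sigma-\delta(2-\tau)\bigr).
\end{equation}
\end{theorem}

\begin{proof}
The bound \eqref{new-lv} is the case $q=1$, after translating the interval by modulating the coefficients. By increasing $T$ we may assume that we are in the setting of Section \ref{group}.

Put $\nu\coloneqq N^{2\sigma-2}$ and $\delta\coloneqq\delta(\eps)$. If $2-2\sigma<\eps/2$, then the term $|W|Z^{1/2}$ in \eqref{hm} can be absorbed into the left-hand side, and $|W|\lesssim N^{2-2\sigma}$. So we may assume $\nu\le N^{-\eps/2}$. Suppose that $|W|\ge N^{4-4\sigma-\delta}$ along a subsequence. We will derive a contradiction. After discarding points we have
\[
\kappa\coloneqq\nu^2|W|\asymp N^{-\delta}.
\]

We first build a test function from $W$. Let
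\[
f_0(c,y)\coloneqq\nu\,1_{|\log y|\le1}\sum_{\omega\in W}\omega(c,y).
\]
As $W$ is separated, $\|\hat f_0\|_\infty\lesssim\nu$ and $\|f_0\|_2^2\lesssim\kappa$. For $\ell,n\sim N$ the cutoff does not affect $(f_0*K*K)(\ell/n)$, since $\log2+\frac15<1$. Therefore
\begin{equation}\label{signal}
\sum_{\ell,n\sim N}a_\ell\overline{a_n}\,(f_0*K*K)(\ell/n)=\nu\sum_{\omega\in W}\hat K(\omega)^2|D(\omega)|^2\ge\kappa N^{2+o(1)}.
\end{equation}

Next we truncate. Let $B=N^\eta$, for a fixed $0<\eta\le\eps/32$ chosen below. Set
\[
f_1\coloneqq f_01_{|f_0|>B},\qquad f\coloneqq(f_0-f_1)*K,\qquad F\coloneqq f*K.
\]
We have $\|f_1\|_1\le\|f_0\|_2^2/B\lesssim\kappa/B$ and $\|f_1\|_2^2\lesssim\kappa$. By Lemma \ref{spacing}(ii), applied to $f_1*K$, the contribution of $f_1$ to \eqref{signal} is
\[
\lesssim N^2\bigl(\kappa/B+\kappa^{1/2}\Delta^{-1/2}\bigr).
\]
This is smaller than $\kappa N^2$ by a power of $N$. Hence $|\sum_{\ell,n\sim N}a_\ell\overline{a_n}F(\ell/n)|\ge\kappa N^{2+o(1)}$. We apply the Cauchy--Schwarz inequality in $\ell$, and then Proposition \ref{control} with $\alpha_n=\overline{a_n}$. Since $\|f\|_\infty\le B$ and $\|f\|_2^2\lesssim\kappa$, we obtain
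\begin{equation}\label{three}
\kappa^2\lesssim B^2r^2\Delta^{-1/7}+\frac{\|\mathbf H\|_\HS}r+\kappa\Delta^{-1/2}.
\end{equation}
Moreover $|\hat f|\le|\hat K|(\|\hat f_0\|_\infty+\|f_1\|_1)$ and $\nu\ll\kappa/B$. So Lemma \ref{gram} applies with some $U\lesssim\kappa/B$.

It remains to choose $B$ and $r$ so that each term on the right of \eqref{three} is smaller than $\kappa^2\asymp N^{-2\delta}$ by a power of $N$. For the last term this holds because $\delta<\eps/2$.

\textbf{Case 1:} $\delta=\eps^2/2500$. Take $B=N^{\eps/32}$, $j=\lceil64/\eps\rceil$ and $r=Z^{1/j}\le N^{\eps/32}$. The first term is $\lesssim N^{\eps/8-\eps/7}=N^{-\eps/56}$, and $\eps/56>2\delta$. By Lemma \ref{gram}(i) and $j\le65/\eps$, the second term is
\[
\lesssim\kappa^{1-1/2j}(\kappa/B)^{1/j}\ll\kappa N^{-\eps^2/2080},
\]
and $\eps^2/2080>\delta$.

\textbf{Case 2:} $\delta=\eps/140$. Take $B=N^{\eps/200}$ and $r=N^{\eps/17}$. The first term is acceptable because $\frac17-\frac1{100}-\frac2{17}>\frac1{70}$. By Lemma \ref{gram}(ii), the second term is
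\[
\lesssim\kappa^{3/2}N^{-\eps/200}+\kappa N^{-\eps/136},
\]
and we have $\eps/200>\delta/2$ and $\eps/136>\delta$.

In both cases \eqref{three} fails for large $N$, which is the required contradiction.
\end{proof}

For $1/2<\sigma\le3/4$, the bound \eqref{new-lv} is smaller than both bounds in \eqref{classical} whenever $3-2\sigma-\delta(2\sigma-1)<\tau<2$. This range contains the point $\tau=3-2\sigma$ at which those two bounds meet.

The mean value theorem bounds the fourth moment of $D$ by $N^{4+o(1)}$, and a single value of size $N$ attains this. The next result says that values of nearly maximal size are the only way to attain it.

\begin{corollary}[Fourth moment]\label{fourth}
Fix $0<\eps\le1$, and let $qT\le N^{2-\eps}$. For any $1$-bounded $a_n$ and any separated set $W$,
\[
\sum_{\omega\in W}|D(\omega)|^4\ll N^2\log^2N\,\max_{\omega\in W}|D(\omega)|^2+N^{4-\delta(\eps)+o(1)}.
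\]
\end{corollary}

\begin{proof}
Let $W_1$ be the part of $W$ on which $|D|>N^{1-\eps/8}$. When \eqref{hm} is applied to $W_1$, the term involving $|W_1|$ can be absorbed. Thus $\sum_{W_1}|D|^2\ll N^2\log^2N$, which accounts for the first term. The points with $|D|<N^{1/2}$ contribute $O(qTN^2)=O(N^{4-\eps})$.

Split the remaining points dyadically according to $|D|$, and consider the class with the largest contribution. After passing to a subsequence, $|D|=N^{\sigma+o(1)}$ on this class for some fixed $1/2\le\sigma\le1-\eps/8$. By Theorem \ref{main} it contributes $\lesssim N^{2+2\sigma}+N^{4-\delta(\eps)}$. Finally $2+2\sigma\le4-\eps/4\le4-\delta(\eps)$.
\end{proof}

\section{Zero density estimates}

\begin{definition}[Admissible $L$-function]
A fixed Dirichlet series $L(s)=\sum\lambda(n)n^{-s}$ with $\lambda(1)=1$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] the coefficients of $L$ and of $1/L$ are $O(n^\eta)$ for every fixed $\eta>0$;
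\item[(ii)] $L$ continues holomorphically to $\mathrm{Re}(s)>0$, apart from a possible pole at $s=1$, with polynomial growth in vertical strips;
\item[(iii)] $\int_{-T}^T|L(\frac12+it)|^2\,dt\ll T^{1+o(1)}$ as $T\to\infty$.
\end{itemize}
We write $N_L(\sigma,T)$ for the number of zeroes $\beta+i\gamma$ of $L$ with $\beta\ge\sigma$ and $|\gamma|\le T$.
\end{definition}

The $L$-function of a holomorphic newform, normalised so that the critical line is $\mathrm{Re}(s)=1/2$, is admissible. Here (i) is Deligne's bound, and (iii) follows from the approximate functional equation and the mean value theorem.

For such $L$-functions the classical analogue of Ingham's theorem is
\[
N_L(\sigma,T)\ll T^{\frac{4(1-\sigma)}{3-2\sigma}+o(1)};
\]
see Ivi\'c \cite{ivic}. Cossaboom \cite{cossaboom} recently improved this for $\sigma>7/10$, for Maass forms as well, but retains the classical exponent for $1/2\le\sigma\le7/10$.

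\begin{theorem}[Zero density in degree two]\label{density}
Let $L$ be admissible, and fix $1/2<\sigma\le3/4$. Then
\[
N_L(\sigma,T)\ll T^{\frac{4(1-\sigma)}{3-2\sigma}-\frac14(2\sigma-1)\,\delta(2\sigma-1)+o(1)}.
\]
\end{theorem}

\begin{proof}
Put
\[
\vartheta\coloneqq2\sigma-1,\qquad\tau_1\coloneqq2-\vartheta-\delta(\vartheta),\qquad b\coloneqq1-\vartheta/\tau_1.
\]
Then $1<\tau_1<2$ and $b\ge1/2$. Also $b\le1-\frac\vartheta{2-\vartheta}-\frac14\vartheta\delta(\vartheta)$, which is the exponent in the theorem. So it suffices to prove $N_L(\sigma,T)\ll T^{b+o(1)}$.

We first check that
\begin{equation}\label{range}
\LV(\sigma,\tau)\le b\tau\qquad(\tau_1\le\tau\le2\tau_1).
\end{equation}
If $\tau\ge2$, then \eqref{relations} gives $\LV(\sigma,\tau)\le2(\tau/2-\vartheta)\le b\tau$. If $\tau_1\le\tau<2$, we use \eqref{new-lv}. Its first term is $1-\vartheta\le\tau_1-\vartheta\le b\tau$. For its second term, consider
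\[
b\tau-(2-2\vartheta)+\delta(2-\tau).
\]
This increases with $\tau$, since $b\ge1/2$. At $\tau=\tau_1$ it equals $\delta(2-\tau_1)-\delta(\vartheta)\ge0$. This proves \eqref{range}.

The rest is the usual zero detection argument. Fix a small $\eta>0$, and let $X\coloneqq T^\eta$ and $Y\coloneqq T^{1/\tau_1}$. By Jensen's formula, a unit interval of ordinates up to $2T$ contains $O(\log T)$ zeroes with $\beta\ge1/2$. After a dyadic decomposition, it is thus enough to show that any set of zeroes $\rho=\beta+i\gamma$ with $\beta\ge\sigma$, $T\le|\gamma|\le2T$ and $3T^\eta$-separated ordinates has size $O(T^{b+\eta+o(1)})$.

Let $M(s)$ be the Dirichlet series of $1/L$ truncated to $n\le X$. Then $LM=1+\sum_{n>X}c_nn^{-s}$, where $c_n\ll T^{o(1)}$ for $n\le T$. We have
\[
e^{-1/Y}+\sum_{n>X}c_nn^{-\rho}e^{-n/Y}=\frac1{2\pi i}\int_{(2)}(LM)(\rho+w)\Gamma(w)Y^w\,dw.
\]
Move the contour to $\mathrm{Re}(w)=1/2-\beta$. The pole at $w=0$ is cancelled by the zero, and any pole of $L$ contributes $o(1)$. Hence each zero satisfies
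\[
\int_{|v|\le\log^2T}|(LM)(\tfrac12+i\gamma+iv)|\,dv\gg Y^{\vartheta/2}\quad\text{or}\quad\Bigl|\sum_{X<n\le Y\log^2T}c_nn^{-\rho}e^{-n/Y}\Bigr|\gg1.
\]
On the critical line $|M|^2\ll T^{\eta+o(1)}$. By the Cauchy--Schwarz inequality and the mean square bound for $L$, the first alternative holds for $O(T^{1+\eta+o(1)}Y^{-\vartheta})=O(T^{b+\eta+o(1)})$ of the zeroes.

For the second alternative, write $c_n'\coloneqq c_ne^{-n/Y}$ on the range of summation. Losing a factor $O(\log T)$, we may assume that one dyadic block $N<n\le2N$, with $X\le N\le Y\log^2T$, contributes $\gg1/\log T$ for every zero. Expand $(n/N)^{-\beta}$, smoothly cut off outside this block, as a Fourier integral in $\log n$. The transform decays rapidly, uniformly in $\beta$. So each zero gives a point $t$ with $|t-\gamma|\le T^\eta$ and
\[
\Bigl|\sum_{N<n\le2N}c_n'n^{-it}\Bigr|\gg N^\sigma/\log T.
\]
These points are $1$-separated. Pass to a subsequence on which $T=N^{\tau+o(1)}$, where $\tau_1\le\tau\le1/\eta$. The number of points is then $O(N^{\LV(\sigma,\tau)+o(1)})$. Choose a natural number $j$ with $\tau_1\le\tau/j\le2\tau_1$. By \eqref{relations} and \eqref{range}, $\LV(\sigma,\tau)\le j\LV(\sigma,\tau/j)\le b\tau$. So there are $O(T^{b+o(1)})$ points. Letting $\eta\to0$ completes the proof.
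\end{proof}

\section{Products of two primes}

Matom\"aki and Ter\"av\"ainen \cite{mt-short} found products of two primes in almost all intervals of length $\log^{2.1}x$, by taking one of the primes very small. Corollary \ref{fourth} treats the opposite case, in which the two primes have the same size.

\begin{theorem}[Almost all short intervals]\label{intervals}
Fix $0<\eps\le1$ and $A>0$, and let $\theta\coloneqq N^{\eps-2}$. For all $x\in[2N^2,3N^2]$ outside a set of measure $O(N^2\log^{-A}N)$,
\[
\sum_{\substack{p,p'\sim N\\ x<pp'\le xe^\theta}}\log p\,\log p'=\bigl(1+O(\log^{-A}N)\bigr)\,\theta x\log\frac{4N^2}x.
\]
\end{theorem}

\begin{proof}
Let $R(x)$ be the sum on the left minus the area of the set of $(y,y')\in[N,2N]^2$ with $x<yy'\le xe^\theta$. For $x\in[2N^2,3N^2]$ this area is $(1+O(\theta))\theta x\log(4N^2/x)$. Put
\[
P(t)\coloneqq\sum_{p\sim N}p^{-it}\log p,\qquad P_0(t)\coloneqq\int_N^{2N}y^{-it}\,dy\ll\frac N{1+|t|}.
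\]
By Plancherel's theorem,
\[
\int_0^\infty|R(x)|^2\,\frac{dx}x\ll\int_{-\infty}^\infty|P(t)^2-P_0(t)^2|^2\min(\theta^2,t^{-2})\,dt.
\]
By Chebyshev's inequality, it suffices to bound the right-hand side by $O(\theta^2N^4\log^{-3A}N)$.

Let $T_0\coloneqq\log^{2A+10}N$ and $T_1\coloneqq N^{2-\eps/2}$. The Vinogradov--Korobov zero-free region gives
\[
P(t)-P_0(t)\ll N\exp(-(\log N)^{1/4})\qquad(|t|\le N^2).
\]
This disposes of $|t|\le T_0$, and shows that $P(t)\ll N/T_0$ for $T_0<|t|\le T_1$.

On the latter range, choose a maximum of $|P|$ in each unit interval, and split these points into two $1$-separated sets. Corollary \ref{fourth}, with $q=1$ and with $\eps/2$ in place of $\eps$, applies to $P/\log2N$ and gives
\[
\int_{T_0<|t|\le T_1}\bigl(|P|^4+|P_0|^4\bigr)\,dt\ll\frac{N^4\log^4N}{T_0^2}.
\]
Finally, \eqref{mvt} applied to $P^2$ shows that the range $|t|>T_1$ contributes $\lesssim N^2/T_1+N^4/T_1^2\ll N^\eps$. Since $\theta^2N^4=N^{2\eps}$, the claim follows.
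\end{proof}

Products of primes at most $q$ in residue classes modulo $q$ are studied in \cite{mt-ap}. For the next result the primes need only be slightly larger than $q^{1/2}$, and a counting argument shows that this exponent cannot be lowered.

\begin{theorem}[Almost all residue classes]\label{progressions}
Fix $0<\eps\le1/2$. There is a fixed $c>0$ such that, for large $q$, all but $O(\varphi(q)q^{-c})$ reduced classes modulo $q$ contain a product $pp'$ of primes $p,p'\sim q^{1/2+\eps}$. In particular, every reduced class contains a product of four such primes.
\end{theorem}

\begin{proof}
Let $N\coloneqq q^{1/2+\eps}$, so that $q=N^{2-\eps'}$ with $\eps'=4\eps/(1+2\eps)\in(0,1]$. Put $P(\chi)\coloneqq\sum_{p\sim N}\chi(p)\log p$. For the principal character, $P(\chi_0)\asymp N$. For every other $\chi$, the zero-free half-plane of \cite{openai} and the explicit formula give $P(\chi)\lesssim N^{7/8}$. Corollary \ref{fourth}, with $T=1$, therefore yields
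\[
\sum_{\chi\ne\chi_0}|P(\chi)|^4\lesssim N^{4-\delta(\eps')}.
\]
Let $R(a)$ be the sum of $\log p\,\log p'$ over $p,p'\sim N$ with $pp'\equiv a\pmod q$. By orthogonality,
\[
\sum_{(a,q)=1}\Bigl|R(a)-\frac{P(\chi_0)^2}{\varphi(q)}\Bigr|^2=\frac1{\varphi(q)}\sum_{\chi\ne\chi_0}|P(\chi)|^4.
\]
Hence the number of reduced classes with $R(a)=0$ is $\lesssim\varphi(q)N^{-\delta(\eps')}$. The last assertion holds because a set containing more than half of a finite group has the whole group as its product set.
\end{proof}

\end{document}
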